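\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exe}[thm]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mean}{mean}

\begin{document}
\title[Failure of the Weyl law in higher dimensions]{Failure of the Weyl law and the strong closing lemma in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generic density and equidistribution of periodic orbits on surfaces rest on a Weyl law for spectral invariants and on the strong closing lemma that it implies. We prove that both fail for Hamiltonian diffeomorphisms of every simply connected closed symplectic manifold of dimension at least six with $b_2 \geq 3$, unless the symplectic class lies in a countable union of hyperplanes. The same holds in dimension four for del Pezzo surfaces of degree at most seven. For the remaining classes on these manifolds, including the monotone ones, no Weyl law can hold for invariants that vary continuously with the symplectic form. The proof moves a symplectic torus around a loop so that it comes back translated by an irrational vector.
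\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Statement of main results}
A $C^\infty$-generic Hamiltonian diffeomorphism of a closed surface has a dense set of periodic points, by Asaoka--Irie \cite{AI}, and an equidistributed sequence of periodic orbits, by Prasad \cite{Prasad}. Behind such results is a \emph{Weyl law}: there are spectral invariants, each a combination of actions of periodic orbits, which in the limit recover the mean value of the Hamiltonian \cite{CGPZ, EH, CGHMSS}. A positive perturbation raises the mean, so some periodic orbit must pass through its support. A central question since these works has been whether this mechanism exists in higher dimensions. We show that on most symplectic manifolds it does not.

Throughout, $(M,\omega)$ is a closed, connected symplectic manifold of dimension $2n \geq 4$. Following Irie \cite{IrieStrong} and \c{C}ineli--Seyfaddini \cite{CS}, we say that $\phi \in \Ham(M,\omega)$ has the \textbf{strong closing property} if, for every nonzero smooth function $H \geq 0$ on $M$, there is $t \in [0,1]$ such that $\phi \circ \phi^t_H$ has a periodic point in $\supp H$. Set
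$$\Pi = \{A \in H_2(M;\bZ) \,|\, A \text{ is spherical and } c_1(A) = 0\}.$$
We say that $\omega$ has \textbf{dense periods} if the group $\omega(\Pi)$ is dense in $\bR$. Since $\Pi$ is finitely generated, this means that $\omega(\Pi)$ contains two numbers that are linearly independent over $\bQ$.

\begin{thm}\label{thm:main}
Suppose that $\dim M \geq 6$ and that $\omega$ has dense periods. For every nonempty open set $U \subset M$ there are $\phi \in \Ham(M,\omega)$ and a nonzero function $H \geq 0$ supported in $U$ such that, for every $t \in \bR$, the map $\phi \circ \phi^t_H$ has no periodic point in $\supp H$.
\end{thm}

\begin{thm}\label{thm:four}
Let $M$ be the blow-up of $\bC P^2$ at $k$ general points, where $2 \leq k \leq 8$, and let $\omega$ be a K\"ahler form with dense periods. Then the conclusion of Theorem \ref{thm:main} holds with $U = M$.
\end{thm}

The hypothesis is the typical case, and it is met by very simple manifolds.

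\begin{exe}
Let $M$ be simply connected with $b_2(M) \geq 3$. Then $\Pi$ has rank at least two. So $\omega$ has dense periods unless $[\omega]$ lies in a countable union of hyperplanes of $H^2(M;\bR)$.
\end{exe}

\begin{exe}
The product of three spheres of areas $1$, $2$ and $\sqrt{2}$ has dense periods. So does the two-point blow-up of $\bC P^2$ in which a line has area $1$ and the exceptional curves have areas $1/4$ and $\sqrt{2}/8$. Both manifolds are toric.
\end{exe}

These theorems exclude a Weyl law for invariants of any origin. An \textbf{action selector} is a continuous function of the Hamiltonian whose values are rational combinations of actions of periodic orbits, of any periods, up to a fixed countable set of constants. A sequence $\{c_k\}$ of action selectors \textbf{satisfies the Weyl law} if
\begin{equation}\label{eq:weyl}
\lim_{k \to \infty} \big(c_k(G') - c_k(G)\big) = \mean(G') - \mean(G)
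\end{equation}
for all Hamiltonians $G$ and $G'$. Precise definitions are in \S\ref{subsec:selectors}.

\begin{thm}\label{thm:weyl}
Let $(M,\omega)$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:four}. There are Hamiltonians $G$ and $G'$ with different means such that $c(G) = c(G')$ for every action selector $c$. In particular, no sequence of action selectors satisfies the Weyl law.
\end{thm}

Mak--Seyfaddini--Smith \cite{MSS} proposed to prove the smooth closing lemma in higher dimensions by deriving a Weyl law from the orbifold Floer theory of the symmetric products of $M$. By Theorem \ref{thm:weyl}, neither this nor any other construction can produce a Weyl law on the manifolds above. The variational proof of equidistribution in \cite{Prasad} starts from \eqref{eq:weyl}, so it has no counterpart there either.

There is also an obstruction with no arithmetic hypothesis. We say that an action selector for $\omega_0$ is \textbf{stable} if it extends to a family of action selectors, one for each symplectic form near $\omega_0$, which is jointly continuous in the form and the Hamiltonian.

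\begin{thm}\label{thm:stable}
Let $(M,\omega_0)$ be simply connected with $\dim M \geq 6$ and $b_2(M) \geq 3$, or let $M$ be as in Theorem \ref{thm:four} and let $\omega_0$ be any K\"ahler form. There are Hamiltonians $G$ and $G'$ with different means such that $c(G) = c(G')$ for every stable action selector $c$.
\end{thm}

So a Weyl law on the monotone $S^2 \times S^2 \times S^2$, if there is one, must use invariants that do not survive a deformation of the symplectic form. Stability is a real restriction, and we do not claim that any particular Floer-theoretic invariant has it. Our last result shows that the counterexamples need not be complicated maps.

\begin{thm}\label{thm:identity}
Suppose that $\dim M \geq 8$ and that $\omega$ has dense periods. There is a function $K \in C^\infty(M)$ such that, for every $\epsilon > 0$, the map $\phi^\epsilon_K$ fails to have the strong closing property.
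\end{thm}

We now describe earlier work. In higher dimensions, the strong closing property has been proved for ellipsoids by Chaidez--Datta--Prasad--Tanny \cite{CDPT}, for a class of pseudo-rotations by \c{C}ineli--Seyfaddini \cite{CS}, and for related examples by Xue \cite{Xue}. Hutchings \cite[\S1.6]{Hutchings} gives an index-theoretic reason not to expect a Weyl law. The closest negative results are those of Zehnder \cite{Zehnder} and Herman \cite{Herman}, on tori with irrational symplectic forms, and of Usher \cite{Usher}, on many other closed manifolds. They give an interval of energy levels without closed characteristics, and failure of the strong closing property on those manifolds is an immediate consequence. Such an interval forces the Hofer--Zehnder capacity to be infinite. It therefore cannot exist in a product of spheres or in the surfaces of Theorem \ref{thm:four}, where this capacity is finite \cite{Lu}.

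Our source of aperiodicity, an irrational translation of a torus, is that of Zehnder and Herman. What is new is that it can be installed on an open set of any manifold as above. The fact that periods of $\omega$ let a Hamiltonian isotopy return a submanifold to a shifted position is familiar for Lagrangian tori, from Chekanov--Schlenk \cite{ChS}. Related constructions disprove Lagrangian Poincar\'e recurrence \cite{BS, Schmitz}.

We stress what is not proved here. Our theorems do not decide whether $C^\infty$-generic Hamiltonian diffeomorphisms have dense periodic points in higher dimensions, since other perturbations of our maps may well create periodic orbits. They do not decide the strong closing property for rational symplectic forms, for $\bC P^n$, or for Reeb flows.

\subsection{Outline of proofs}
We construct a loop of embedded symplectic tori in $M$ along which the two generating circles of the torus sweep out prescribed classes $A_1, A_2 \in \Pi$. In dimension at least six this is done by corrugation. In dimension four the tori are members of a pencil of cubics. Because $c_1$ vanishes on $A_1$ and $A_2$, a whole tubular neighborhood can be carried around the loop.

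This motion is not Hamiltonian, as it has flux $(\omega(A_1), \omega(A_2))$. We cancel the flux by translating along the torus during the motion. The result extends to a Hamiltonian isotopy of $M$, whose time-one map preserves the neighborhood and acts on it by irrational translations. A Hamiltonian that depends only on the distance to the torus does not alter these translations, however large it is. It changes the mean and creates no periodic orbit.

\subsection{Organization of the paper}
Definitions and the local model are in \S\ref{sec:prelim}. The supporting lemmas are stated in \S\ref{sec:lemmas} and used in \S\ref{sec:proofs} to prove the theorems. They are themselves proved in \S\ref{sec:supportingProofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonians}
Put $S^1 = \bR/\bZ$. The vector field of a Hamiltonian $H$ is defined by $\iota_{X_H}\omega = dH$, and its flow is $\phi^t_H$. Let $\cH(M)$ be the space of smooth functions on $S^1 \times M$ that vanish near $\{0\} \times M$, with the $C^\infty$ topology. Set
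$$\mean(G) = \Big(\int_M \omega^n\Big)^{-1} \int_0^1 \int_M G_s\, \omega^n\, ds.$$
Fix smooth nondecreasing surjections $\beta_1, \beta_2 : [0,1] \to [0,1]$ whose derivatives are supported in $(0,1/2)$ and $(1/2,1)$ respectively. For $G \in C^\infty([0,1] \times M)$ and $H \in C^\infty(M)$, define $G \star H \in \cH(M)$ by
$$(G \star H)(s,p) = \beta_1'(s) H(p) + \beta_2'(s) G(\beta_2(s), p).$$
Its time-one map is $\phi^1_G \circ \phi^1_H$, and its mean is $\mean(G) + \mean(H)$.

\subsection{Action selectors}\label{subsec:selectors}
Fix a reference loop in each free homotopy class of loops in $M$. Let $\gamma : \bR/d\bZ \to M$ be a periodic orbit of $G \in \cH(M)$ of period $d \geq 1$, and let $W$ be a cylinder from the reference loop to $\gamma$. The \textbf{action} is
$$\cA_G(\gamma, W) = \int_0^d G(s, \gamma(s))\, ds + \int_W \omega.$$
Let $\Spec(G) \subset \bR$ be the $\bQ$-linear span of all of these numbers. An \textbf{action selector} is a continuous map $c : \cH(M) \to \bR$ for which there is a countable set $\Lambda \subset \bR$ with
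$$c(G) \in \Lambda + \Spec(G) \quad \text{for every } G \in \cH(M).$$
The set $\Lambda$ allows for other choices of spanning chains and for shifts by Novikov or bulk parameters. For instance, on a surface the normalized PFH invariants in the Weyl law of \cite[\S2.5]{Prasad} are actions of orbit sets divided by their total period, so they have this form. In the definition of stability, the space of symplectic forms carries the $C^\infty$ topology and $\Lambda$ may depend on the form.

\subsection{Loops of symplectic tori}
Let $T = \bR^2/\bZ^2$, with coordinates $(x,y)$ and oriented circles $C_1 = \{y = 0\}$ and $C_2 = \{x = 0\}$. A \textbf{loop of symplectic tori} is a smooth map $F : S^1 \times T \to M$ such that each $f_s = F(s, \cdot)$ is an embedding and $f_s^*\omega$ is a positive area form. It determines three homology classes
$$A_0 = F_*[\{0\} \times T], \qquad A_1 = F_*[S^1 \times C_1], \qquad A_2 = F_*[S^1 \times C_2].$$
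We call $A_1$ and $A_2$ the \textbf{swept classes}, and we call $F$ \textbf{admissible} if $c_1(A_1) = c_1(A_2) = 0$. We write
$$\ell = \omega(A_0) > 0, \qquad m = c_1(A_0), \qquad a_1 = \omega(A_1), \qquad a_2 = \omega(A_2).$$

\subsection{The model neighborhood}\label{subsec:model}
Let $L \to T$ be a Hermitian line bundle of degree $m$. Choose a connection form $\Theta$ on the complement of the zero section, with integral $1$ over the circles in the fibers and with $d\Theta = -m\, dx \wedge dy$. If $m = 0$ we take the trivial bundle and connection. For $(z,w) \in L \oplus \bC^{n-1-1} = L \oplus \bC^{n-2}$, put $h = \pi|z|^2$ and $\rho = h + \pi|w|^2$. The form $h\Theta$ is smooth on $L$. If $|m|r < \ell$, then
$$\Omega = \ell\, dx \wedge dy + d(h\Theta) + \omega_{\bC^{n-2}} = (\ell - mh)\, dx \wedge dy + dh \wedge \Theta + \omega_{\bC^{n-2}}$$
is symplectic on $V_r = \{\rho < r\}$. We need two kinds of flows on $V_r$.

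First, the Hamiltonian flow of a function of $\rho$ rotates the fibers. It preserves $x$, $y$, $h$ and $\rho$.

Second, let $\alpha = \alpha_1 dx + \alpha_2 dy$ have constant coefficients. The vector field $Y_\alpha$ with $\iota_{Y_\alpha}\Omega = \alpha$ is the horizontal lift of
\begin{equation}\label{eq:Y}
\frac{\alpha_2\, \partial_x - \alpha_1\, \partial_y}{\ell - mh}.
\end{equation}
Its flow is complete and symplectic, and it preserves $h$ and $w$.

\section{Supporting lemmas}\label{sec:lemmas}

\subsection{Existence of loops}
The first lemma is a case of Gromov's $h$-principle \cite[\S3.4.2]{Gromov}. We will give a direct proof.

\begin{lem}[Loops in high dimensions]\label{lem:loops}
Suppose that $\dim M \geq 6$. Let $A_0, A_1, A_2$ be spherical classes with $\omega(A_0) > 0$, and let $U \subset M$ be a nonempty open set. There is a loop of symplectic tori with classes $A_0, A_1, A_2$ such that $f_0(C_1) \subset U$.
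\end{lem}

\begin{lem}[Loops of cubics]\label{lem:cubics}
Let $M$ be as in Theorem \ref{thm:four}. There is a finite set $\cS \subset \Pi$ spanning $\Pi \otimes \bQ$ with the following property. For any $S, S' \in \cS$ there is a loop of tori, symplectic for every K\"ahler form, whose swept classes are $\pm S$ and $\pm S'$.
\end{lem}

\subsection{Trading flux for a translation}

\begin{lem}\label{lem:flux}
Let $F$ be an admissible loop of symplectic tori. There are $r > 0$, a symplectic embedding $j : (V_r, \Omega) \to (M,\omega)$ with $j(C_1) = f_0(C_1)$, and $G \in C^\infty(S^1 \times M)$ such that $\phi^1_G \circ j = j \circ \psi$. Here $\psi$ is a diffeomorphism of $V_r$ that preserves $h$ and $w$ and acts on the base coordinates by
\begin{equation}\label{eq:translation}
(x,y) \mapsto \Big(x - \frac{a_2}{\ell - mh},\; y + \frac{a_1}{\ell - mh}\Big).
\end{equation}
If $\omega_\tau$ is a smooth family of symplectic forms with $\omega_0 = \omega$, then for small $|\tau|$ the data for $(F, \omega_\tau)$ can be chosen with $r$ fixed and with $j$ and $G$ smooth in $\tau$.
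\end{lem}

\subsection{The size of the spectrum}

\begin{lem}\label{lem:null}
For every $G \in \cH(M)$, the set $\Spec(G)$ has Lebesgue measure zero.
\end{lem}

\subsection{A theorem of Gromov}
The following result is used only for Theorem \ref{thm:identity}.

\begin{thm}[{\cite[\S3.4.2]{Gromov}, \cite[Theorem 12.1.1]{EM}}]\label{thm:gromov}
Let $(N, \omega_N)$ be an open symplectic manifold with $\dim N \leq \dim M - 2$. Let $e : N \to M$ be an embedding with $e^*[\omega] = [\omega_N]$. Suppose that $de$ is homotopic, through injective bundle maps covering $e$, to a symplectic bundle map. Then $e$ is isotopic to an embedding $e'$ with $(e')^*\omega = \omega_N$.
\end{thm}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{The main propositions}
Let $F$ be an admissible loop of symplectic tori, and take $j$ and $G$ from Lemma \ref{lem:flux}. Put $\phi = \phi^1_G$ and $V = j(V_r)$, so that $\phi(V) = V$. We identify $V$ with $V_r$, and we extend compactly supported functions on $V$ by zero.

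\begin{prop}\label{prop:aperiodic}
Let $H \in C^\infty_c(V)$. Assume one of the following:
\begin{enumerate}
\item $m = 0$, the number $a_1/\ell$ is irrational, and $H$ does not depend on $x$;
\item $a_1$ and $a_2$ are linearly independent over $\bQ$, and $H$ is a function of $\rho$.
\end{enumerate}
Then for every $t \in \bR$, the map $\phi \circ \phi^t_H$ has no periodic point in $V$.
\end{prop}

\begin{proof}
In case (1), $V$ is the symplectic product of $T$ and a ball. The flow of $H$ preserves $y$, because $\partial_x H = 0$. By \eqref{eq:translation}, the map $\phi \circ \phi^t_H$ adds the irrational number $a_1/\ell$ to $y$.

In case (2), the flow of $H$ preserves $x$, $y$ and $h$. Hence $\phi \circ \phi^t_H$ preserves $h$ and acts on $(x,y)$ by \eqref{eq:translation}. For each value of $h$, the translation vector is a nonzero real multiple of $(-a_2, a_1)$. It does not lie in $\bQ^2$, since $a_1/a_2$ is irrational.
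\end{proof}

\begin{prop}\label{prop:blind}
Let $G \in C^\infty([0,1] \times M)$, let $V$ be an open set with $\phi^1_G(V) = V$, and let $H \in C^\infty_c(V)$. Suppose that $\phi^1_G \circ \phi^t_H$ has no periodic point in $V$ for any $t \in [0,1]$. Then $c(G \star H) = c(G \star 0)$ for every action selector $c$.
\end{prop}

\begin{proof}
A periodic orbit of $G \star tH$ lies outside $V$ at all integer times. Since $H$ vanishes near $M \setminus V$, the orbit is stationary during the first half of each unit time interval, and $H$ vanishes on it there. It is therefore a periodic orbit of $G \star t'H$ for every $t' \in [0,1]$, with the same actions. So $\Spec(G \star tH)$ does not depend on $t$. The continuous function $t \mapsto c(G \star tH)$ takes its values in $\Lambda + \Spec(G \star 0)$, which has measure zero by Lemma \ref{lem:null}. Hence this function is constant.
\end{proof}

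\subsection{Proof of Theorem \ref{thm:main}}
Choose $A_0, A_1 \in \Pi$ with $\omega(A_0) > 0$ and $\omega(A_1)/\omega(A_0)$ irrational, and put $A_2 = 0$. Lemma \ref{lem:loops} gives an admissible loop with $m = 0$ and $f_0(C_1) \subset U$. Apply Lemma \ref{lem:flux}. The set $j^{-1}(U)$ is a neighborhood of the compact circle $\{y = 0,\, \rho = 0\}$. It therefore contains the support of a nonzero function $H \geq 0$ that depends only on $y$ and $\rho$. Now apply Proposition \ref{prop:aperiodic}(1). \qed

\subsection{Proof of Theorem \ref{thm:four}}
The set $\cS$ of Lemma \ref{lem:cubics} spans $\Pi \otimes \bQ$, and $\omega$ has dense periods. So there are $S, S' \in \cS$ whose areas are linearly independent over $\bQ$. Apply Lemma \ref{lem:flux} to the corresponding loop, and then Proposition \ref{prop:aperiodic}(2) to any nonzero $H \geq 0$ in $C^\infty_c(V)$ that is a function of $\rho$. \qed

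\subsection{Proof of Theorem \ref{thm:weyl}}
In both proofs above, $G$, $V$ and $H$ satisfy the hypotheses of Proposition \ref{prop:blind}. Every action selector thus takes the same value on $G \star 0$ and $G \star H$. The means of these Hamiltonians differ by $\mean(H) > 0$. \qed

\subsection{Proof of Theorem \ref{thm:stable}}
We first find an admissible loop whose swept classes are linearly independent in $H_2(M;\bR)$. In dimension four, Lemma \ref{lem:cubics} provides one, since $\Pi$ has rank $k \geq 2$. In the other case, every class in $H_2(M;\bZ)$ is spherical. So there is a spherical class $A_0$ of positive area and there are independent classes $A_1, A_2 \in \Pi$, and Lemma \ref{lem:loops} applies.

Choose a closed two-form $\eta$ such that $\eta(A_1)$ and $\eta(A_2)$ are linearly independent over $\bQ$, and put $\omega_\tau = \omega_0 + \tau\eta$. For $(p,q) \in \bZ^2 \setminus \{0\}$, the equation $p\,\omega_\tau(A_1) + q\,\omega_\tau(A_2) = 0$ has exactly one solution $\tau$. Hence there is a sequence $\tau_i \to 0$ along which $\omega_{\tau_i}(A_1)$ and $\omega_{\tau_i}(A_2)$ are independent over $\bQ$.

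Let $j_\tau$ and $G_\tau$ be the smooth families from Lemma \ref{lem:flux}. Fix a nonzero function $H \geq 0$ of $\rho$ with compact support in $V_r$, and put $H_\tau = H \circ j_\tau^{-1}$. Let $c(\omega, \cdot)$ be a continuous family of action selectors defined for $\omega$ near $\omega_0$. Propositions \ref{prop:aperiodic}(2) and \ref{prop:blind} give
$$c(\omega_{\tau_i}, G_{\tau_i} \star H_{\tau_i}) = c(\omega_{\tau_i}, G_{\tau_i} \star 0)$$
for all large $i$. In the limit, $c(\omega_0, G_0 \star H_0) = c(\omega_0, G_0 \star 0)$. These two Hamiltonians do not depend on $c$, and their means differ. \qed

\subsection{Proof of Theorem \ref{thm:identity}}
Take $A_0, A_1 \in \Pi$ and $A_2 = 0$ as in the proof of Theorem \ref{thm:main}, and let $F : S^1 \times T \to M$ have these classes. On $N = S^1 \times T \times (-1,1)$, with coordinates $(s,x,y,I)$, consider the symplectic form
$$\omega_N = \ell\, dx \wedge dy + a_1\, ds \wedge dx + dI \wedge ds.$$
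This is a piece of Zehnder's example \cite{Zehnder}.

Since $\dim M \geq 8$, a generic perturbation of $F$ is an embedding whose normal bundle has a nowhere vanishing section. It extends to an embedding $e : N \to M$, and $e^*[\omega] = [\omega_N]$ because the two classes agree on the three coordinate tori. The manifold $N$ retracts to a $3$-complex, over which complex vector bundles of a given rank are classified by $c_1$. So $e^*TM$ and $TN$ are trivial symplectic bundles, and there is an injective symplectic bundle map $TN \to e^*TM$. It is homotopic to $de$ through injective maps, because the Stiefel manifold of $4$-frames in $\bR^{2n}$ is $(2n-5)$-connected and $2n - 5 \geq 3$.

Theorem \ref{thm:gromov} gives a symplectic embedding of $N$. Its normal bundle has $c_1 = 0$, so it is trivial. By the symplectic neighborhood theorem, $M$ contains a symplectic product
$$V = S^1 \times T \times (-\delta, \delta) \times B,$$
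where $B \subset \bC^{n-2}$ is a small ball with coordinate $w$. After shrinking $V$, there is $K \in C^\infty(M)$ with $K = I$ on $V$. A direct computation gives
$$X_I = -\partial_s - (a_1/\ell)\, \partial_y.$$

Given $\epsilon > 0$, choose a nonzero $H \geq 0$ in $C^\infty_c(V)$ that depends only on $I$ and $|w|^2$ and satisfies $|\partial_I H| < \epsilon$. For $t \in [0,1]$, the map $\phi^\epsilon_K \circ \phi^t_H$ preserves $V$, $I$ and $|w|$. It translates $(s,y)$ by
$$-(\epsilon + t\, \partial_I H)\,(1, a_1/\ell).$$
This is a nonzero multiple of a vector of irrational slope, so there is no periodic point in $V$. \qed

\section{Proofs of supporting lemmas}\label{sec:supportingProofs}

\subsection{Proof of Lemma \ref{lem:loops}}

\subsubsection{A smooth map with the right classes}
Fix $p \in U$. Represent each $A_i$ by a smooth map from a disk to $M$ that equals $p$ near the boundary. In $S^1 \times T$, take thin disjoint solid tori $N_0, N_1, N_2$ around the circles
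$$\{x = y = \tfrac14\}, \qquad \{s = \tfrac14,\, x = \tfrac12\}, \qquad \{s = y = \tfrac12\}.$$
On $N_i$, let $F$ be the projection to the cross-sectional disk, suitably oriented, followed by the map representing $A_i$. Put $F = p$ elsewhere. The tori $\{s = 0\}$, $\{y = 0\}$ and $\{x = 0\}$ meet only $N_0$, $N_1$ and $N_2$ respectively, each in one disk. So $F$ has the required classes, and $f_0(C_1) = \{p\}$. Both the classes and the condition $f_0(C_1) \subset U$ persist under $C^0$-small changes of $F$.

\subsubsection{Decomposing the error}
Let $\sigma = \ell\, dx \wedge dy$. The form $\sigma - f_s^*\omega$ is exact on $T$ for each $s$, so
$$\sigma - f_s^*\omega = d_T(P\, dx + Q\, dy)$$
for smooth functions $P, Q$ on $S^1 \times T$. Here $d_T$ is the differential along $T$. After adding constants, we may assume $P, Q > 0$. Cover $S^1 \times T$ by the interiors of finitely many closed coordinate cubes $D_i$, each mapped by $F$ into a Darboux chart. Choose smooth functions $\chi_i$ supported in these interiors with $\sum \chi_i^2 = 1$. Then $P\, dx + Q\, dy$ is a finite sum of terms $g^2 dx$ and $g^2 dy$, where $g$ is $\chi_i\sqrt{P}$ or $\chi_i\sqrt{Q}$.

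We will show that an arbitrarily $C^0$-small change of $F$ adds $d_T(g^2 dx)$ to $f_s^*\omega$, up to an arbitrarily small uniform error, and likewise for $d_T(g^2 dy)$. We apply this to the terms one after another, keeping each $F(D_i)$ inside its chart. At the end $f_s^*\omega$ is uniformly close to $\sigma$, and hence positive.

\subsubsection{One corrugation}
Let $g$ be supported in the cube $D$, and regard $F|_D$ as a map to $\bR^{2n}$. Since $\dim D = 3 < 2n$, a $C^\infty$-small perturbation makes $\partial_y F$ nowhere zero on $D$. The $\omega$-orthogonal complement of $\partial_y F$, divided by the span of $\partial_y F$, is then a symplectic vector bundle of rank $2n - 2$ over the cube. So there is a bundle $E$ of symplectic planes over $D$ that is $\omega$-orthogonal to $\partial_y F$.

Composing $\partial_y$ with the $\omega$-orthogonal projection to $E$ gives a symplectic connection on $E$ along the $y$-lines. Parallel transport from a face of $D$ yields a smooth frame $e_1, e_2$ of $E$ with
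\begin{equation}\label{eq:frame}
\omega(e_1, e_2) = 1, \qquad \omega(e_i, \partial_y F) = 0, \qquad \omega(e_i, \partial_y e_j) = 0 \qquad (i,j = 1,2).
\end{equation}
For large $R$, put
$$u = \cos(Rx)\, e_1 + \sin(Rx)\, e_2, \qquad v = -\sin(Rx)\, e_1 + \cos(Rx)\, e_2,$$
and let $F' = F + \sqrt{2/R}\, g u$. Then $F' - F = O(R^{-1/2})$, and
$$\partial_x F' = \partial_x F + \sqrt{2R}\, g v + O(R^{-1/2}), \qquad \partial_y F' = \partial_y F + \sqrt{2/R}\,\big((\partial_y g) u + g\, \partial_y u\big).$$
By \eqref{eq:frame}, $\omega(v, \partial_y F) = \omega(v, \partial_y u) = 0$ and $\omega(v,u) = -1$. Therefore
$$\omega(\partial_x F', \partial_y F') = \omega(\partial_x F, \partial_y F) - \partial_y(g^2) + O(R^{-1/2}).$$
As $d_T(g^2 dx) = -\partial_y(g^2)\, dx \wedge dy$, this is the required change. The same construction with $x$ and $y$ exchanged adds $\partial_x(g^2)\, dx \wedge dy = d_T(g^2 dy)$.

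\subsubsection{Embeddedness}
Positivity of $f_s^*\omega$ is $C^1$-open and makes $f_s$ an immersion. The triples $(s, q, q')$ with $q \neq q'$ in $T$ form a manifold of dimension $5 < 2n$. By transversality, after a $C^\infty$-small perturbation none of them satisfies $f_s(q) = f_s(q')$. Each $f_s$ is then an embedding. \qed

\subsection{Proof of Lemma \ref{lem:cubics}}
Since the points are general, they are $k$ of the nine distinct base points of a pencil of cubics whose singular members are twelve nodal cubics. Blowing up all nine points gives a Lefschetz fibration $E \to \bC P^1$ and a blow-down map $\pi : E \to M$. The map $\pi$ embeds each smooth fiber as a complex curve, which is symplectic for every K\"ahler form. Let $A_0$ be the class of these curves. Then $m = c_1(A_0) = 9 - k$ is positive.

Fix two smooth fibers $\Sigma$ and $\Sigma_\infty$, and identify $\Sigma$ with $T$. We use the following standard facts; see \cite[Chapter 8]{GS} and \cite[\S\S5--6]{Lamotke}.
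\begin{itemize}
\item There is a system of twelve vanishing paths whose thimbles $\Delta_1, \ldots, \Delta_{12}$ have boundary $C_1$ for odd indices and $C_2$ for even indices.
\item $E \setminus \Sigma_\infty$ is homotopy equivalent to the union of $\Sigma$ and the thimbles.
\item The monodromy of the loop $\gamma_i$ associated to the $i$-th path is the Dehn twist about $\partial\Delta_i$. In particular, the monodromy group is $SL(2,\bZ)$.
\item The cylinder swept by a curve $C \subset \Sigma$ along $\gamma_i$ has class $\pm(C \cdot \partial\Delta_i)\, \Delta_i$ in $H_2(E, \Sigma)$, with a sign that does not depend on $i$ or $C$.
\end{itemize}

\subsubsection{The set $\cS$}
For $i \equiv j \bmod 2$, let $S_{ij} = \Delta_i - \Delta_j$, a class in $H_2(E)$ that is defined modulo $[\Sigma]$. By the first two facts, these classes and $[\Sigma]$ generate the image of $H_2(E \setminus \Sigma_\infty)$. By the exact sequence of the pair $(E, E \setminus \Sigma_\infty)$, this image consists of all classes that have zero intersection with $\Sigma$. Every class in $H_2(M)$ is the push-forward of such a class, because we may add multiples of the ninth exceptional curve, which is a section and is contracted by $\pi$. So the classes $\pi_* S_{ij}$ generate $H_2(M)$ modulo $A_0$. It follows that the classes
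$$\bar S_{ij} = m\, \pi_* S_{ij} - c_1(\pi_* S_{ij})\, A_0$$
are well defined, lie in $\Pi$, and span $\Pi \otimes \bQ$. They form the set $\cS$.

\subsubsection{The loops}
Let $\gamma$ be a loop of regular values with trivial monodromy. An orientation-preserving diffeomorphism of $T$ that acts trivially on homology is isotopic to the identity. So the fibers over $\gamma$ can be parametrized by a closed loop of embeddings of $T$. Modulo $[\Sigma]$, the classes swept by curves define a homomorphism
$$w_\gamma : H_1(\Sigma) \to H_2(E)/[\Sigma] \subset H_2(E,\Sigma),$$
which is additive in $\gamma$.

If $i \equiv j \bmod 2$, then $\gamma_i\gamma_j^{-1}$ has trivial monodromy. By the last fact, its homomorphism is $C \mapsto \pm(C \cdot \delta) S_{ij}$, where $\delta = \partial\Delta_i$. Conjugating this loop composes its homomorphism with an element of the monodromy group, so $\delta$ can be replaced by any primitive class. Given two pairs $(i,j)$ and $(i',j')$, take $\delta = C_2$ for the first and $\delta = C_1$ for the second, and concatenate. We obtain a loop $\gamma$ with $w_\gamma(C_1) = \pm S_{ij}$ and $w_\gamma(C_2) = \pm S_{i'j'}$.

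Run through $\gamma$ a total of $m$ times and compose with $\pi$. The swept classes are now $\pm\bar S_{ij}$ and $\pm\bar S_{i'j'}$ modulo $A_0$. Precomposing the embeddings with a loop of translations of $T$ adds arbitrary integer multiples of $A_0$ to the two swept classes, independently of each other. We use this to make the equalities exact. \qed

\subsection{Proof of Lemma \ref{lem:flux}}

\subsubsection{Normalizing the area forms}
Write $f_0^*\omega = \lambda\, dx \wedge dy$ and $\bar\lambda(y) = \int_0^1 \lambda(x,y)\, dx$. The coordinates
$$x' = \frac{1}{\bar\lambda(y)} \int_0^x \lambda(u,y)\, du, \qquad y' = \frac{1}{\ell} \int_0^y \bar\lambda(u)\, du$$
define a diffeomorphism of $T$ that is isotopic to the identity and preserves $C_1$, and $f_0^*\omega = \ell\, dx' \wedge dy'$. So we may assume that $f_0^*\omega = \sigma$, where $\sigma = \ell\, dx \wedge dy$.

Next apply Moser's method to the segment from $\sigma$ to $f_s^*\omega$, using the Hodge primitive of their difference. The resulting diffeomorphisms of $T$ are smooth and periodic in $s$, equal the identity at $s = 0$, and form a contractible loop. After precomposing with them, $f_s^*\omega = \sigma$ for all $s$. The three classes and the circle $f_0(C_1)$ are unchanged.

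\subsubsection{Carrying a neighborhood around the loop}
The symplectic normal bundles of the $f_s$ form a bundle $\nu$ over $S^1 \times T$. Since $T$ is parallelizable, $c_1(\nu) = F^*c_1(M)$. By admissibility, this class is $m$ on $\{0\} \times T$ and zero on the other two coordinate tori. Bundles of a given rank over a $3$-complex are classified by $c_1$, so $\nu$ is isomorphic to the pullback of $L \oplus \bC^{n-2}$ from $T$. Fix a symplectic isomorphism.

The exponential map of a fixed metric now gives a loop of embeddings of a neighborhood of the zero section in $L \oplus \bC^{n-2}$. They pull $\omega$ back to forms that agree with $\Omega$ at the points of the zero section. Correct them by Moser's method with the radial homotopy operator, as in the proof of the symplectic neighborhood theorem \cite[\S\S3.2, 3.4]{MS}. This involves no further choices, so it is smooth and periodic in $s$. By compactness there are $r > 0$ and a smooth loop of symplectic embeddings
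$$j_s : (V_{2r}, \Omega) \to (M,\omega), \qquad j_s|_T = f_s, \qquad s \in S^1.$$

\subsubsection{Cancelling the flux}
Define vector fields $Z_s$ on $V_{2r}$ by $dj_s(Z_s) = \partial_s j_s$. The forms $\theta_s = \iota_{Z_s}\Omega$ are closed, since $j_s^*\omega$ does not depend on $s$. As $V_{2r}$ retracts to $T$, we can write
$$\theta_s = \alpha_s + dK_s,$$
where $\alpha_s$ is a combination of $dx$ and $dy$ with constant coefficients, and $K_s$ vanishes at a fixed base point. Both are smooth and periodic in $s$. On the zero section, $\theta_s = \omega(\partial_s f_s, df_s(\cdot))$. Hence
\begin{equation}\label{eq:flux}
\int_0^1 \Big(\int_{C_i} \alpha_s\Big) ds = \int_{S^1 \times C_i} F^*\omega = a_i \qquad (i = 1,2).
\end{equation}

Let $\psi_s$, for $s \in [0,1]$, be the flow of the time-dependent vector field $-Y_{\alpha_s}$. It preserves $h$ and $w$. By \eqref{eq:Y} and \eqref{eq:flux}, the map $\psi = \psi_1$ acts on $(x,y)$ by \eqref{eq:translation}. Moreover,
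\begin{equation}\label{eq:ode}
\partial_s(j_s \circ \psi_s) = dj_s(Z_s - Y_{\alpha_s}) \circ \psi_s, \qquad \iota_{Z_s - Y_{\alpha_s}}\Omega = dK_s.
\end{equation}
Choose $\chi \in C^\infty_c(V_{2r})$ equal to $1$ on $V_r$. Define $G_s = (\chi K_s) \circ j_s^{-1}$ on $j_s(V_{2r})$, and $G_s = 0$ elsewhere. Since $\psi_s$ preserves $V_r$, equation \eqref{eq:ode} says that $s \mapsto j_s(\psi_s(q))$ is a trajectory of $G$ for each $q \in V_r$. Put $j = j_0|_{V_r}$. As $j_1 = j_0$, we obtain $\phi^1_G \circ j = j \circ \psi$.

\subsubsection{Dependence on the form}
For small $|\tau|$, the map $F$ is still an admissible loop of symplectic tori for $\omega_\tau$. The isomorphism chosen for $\nu$ extends to a smooth family in $\tau$, and we keep the metric and the function $\chi$ fixed. All other steps are given by explicit formulas or by flows of vector fields that depend smoothly on the data. So $r$ can be taken uniform, and $j$ and $G$ are smooth in $\tau$. \qed

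\subsection{Proof of Lemma \ref{lem:null}}
Let $\gamma$ be a $d$-periodic orbit with a cylinder $W$. For $p$ near $\gamma(0)$, follow the trajectory from $p$ for time $d$ and return to $p$ along the short geodesic. Let $W_p$ be obtained by adding to $W$ the thin cylinder from $\gamma$ to this loop. Then
$$S(p) = \int_0^d G(s, \phi^s_G(p))\, ds + \int_{W_p} \omega$$
is smooth near $\gamma(0)$. In its first variation, the two terms cancel along the trajectory by Hamilton's equation. What remains is an integral over the closing geodesic, which is zero when that geodesic is constant. Thus every $d$-periodic point near $\gamma(0)$ is a critical point of $S$, and the critical value is the action of its orbit with the cylinder $W_p$.

For each $d$, the set of $d$-periodic points is compact, and a loop has only countably many homotopy classes of cylinders. So there are countably many smooth functions $S_i$, defined on open subsets of $M$, whose critical values include all actions. Every element of $\Spec(G)$ is then a critical value of one of the countably many smooth functions
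$$(p_1, \ldots, p_N) \mapsto q_1 S_{i_1}(p_1) + \cdots + q_N S_{i_N}(p_N), \qquad q_1, \ldots, q_N \in \bQ.$$
Sard's theorem completes the proof. \qed

\end{document}
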